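\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\Lg}{\mathfrak g}
\newcommand{\Lhg}{\hat{\mathfrak g}}
\newcommand{\Ll}{\mathfrak l}
\newcommand{\Lr}{\mathfrak r}
\newcommand{\Le}{\mathfrak e}
\newcommand{\Lsl}{\mathfrak{sl}}
\newcommand{\Lso}{\mathfrak{so}}
\newcommand{\Lsp}{\mathfrak{sp}}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\bh}{\mathbf h}
\newcommand{\be}{\mathbf e}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cat}{/\!/}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\newcommand{\Pf}{{\em Proof}. }
\newcommand{\EPf}{\hfill$\square$}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[The kernel of the radial parts map]{The kernel of the radial parts map\\ of a symmetric space}
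\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the radial parts map of a complex symmetric space is
injective on the quantum Hamiltonian reduction of the isotropy
representation if and only if the space has no factor of type FII or
EIX. With these two exceptions, the reduction is therefore the
spherical subalgebra of a rational Cherednik algebra. We also draw
consequences for invariant distributions on the tangent spaces of
pseudo-Riemannian symmetric spaces.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{symmetric pair} is given by a complex reductive Lie algebra
$\Lhg$ and an involution $\hat\tau$, with decomposition $\Lhg=\Lg+V$
into $\pm1$-eigenspaces. Let $\hat G$ be the adjoint group and $G$ the
connected subgroup corresponding to $\Lg$. The action of $G$ on $V$ is
the basic example of a polar orthogonal representation
\cite{KR,DK,GG}. Let $D$ be the algebra of differential operators on
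$V$ with polynomial coefficients, and let $\tau(\Lg)\subset D$ be the
space of vector fields of the action. The algebra
\[ \cA=D^G/(D\tau(\Lg))^G \]
is called the \emph{quantum Hamiltonian reduction}. Its action on
$\C[V]^G$ defines the \emph{radial parts map} $\rad$ from $\cA$ to the
differential operators on $V\cat G$. The problem is to decide whether
$\rad$ is injective. It matters in harmonic analysis because $\cA$
acts on the invariant distributions on every real form of $V$,
including those with singular support, whereas it is the image of
$\rad$ that one can compute.

For adjoint actions, Harish-Chandra \cite{HC} showed that an invariant
operator which kills the invariant polynomials kills all invariant
distributions, and Levasseur and Stafford \cite{LS1} proved the
injectivity of $\rad$. In \cite{LS2} they treated the \emph{nice}
pairs of Sekiguchi \cite{Se}, whose restricted root multiplicities
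satisfy $m_\alpha+m_{2\alpha}\leq2$: \emph{for a nice pair, the
annihilator of $\C[V]^G$ in $D$ is $D\tau(\Lg)$.} Bellamy, Levasseur,
Nevins and Stafford \cite{BLNS} proved that the image of $\rad$ is
always the spherical subalgebra $A_\kappa$ of a rational Cherednik
algebra, and that $\rad$ is injective whenever $A_\kappa$ is a simple
ring. For some further classical pairs, injectivity can be extracted
from work on commuting schemes (see Lemma~\ref{classical}). To our
knowledge the general case has remained open. In
section~\ref{sec:classif} we settle it.

\begin{thm}\label{main}
The radial parts map of a symmetric pair is injective if and only if
the pair has no irreducible factor of type
\[ \mathrm{FII}=(\mathfrak f_4,\Lso_9)\qquad\mbox{or}\qquad
\mathrm{EIX}=(\Le_8,\Le_7+\Lsl_2). \]
For each of these two pairs, the kernel is nonzero and
finite-dimensional.
\end{thm}

In particular, the theorem of \cite{LS2} does not extend to all
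symmetric pairs. The exception FII is elementary. It comes from the
invariant measure on the cone of pure spinors, and is akin to the
failures of density of orbital integrals found in rank one by Rader and
Rallis \cite{RR}. The exception EIX comes from a nilpotent orbit of
codimension $17$, and we detect it by means of the characters of the
Weyl group of type $F_4$.

Geatti and Gorodski \cite{GG} study a non-compact form of an orthogonal
representation by choosing a Cartan pair, answering their question on
the compact real form, and carrying the answer back through the
complexification. One step of our proof also uses the compact real form. On
the compact form, the annihilator of the invariant polynomials is the
annihilator of the invariant Schwartz functions, so it is stable under
the Fourier transform (section~\ref{prelim}). Combined with induction
on slices, this confines the kernel of $\rad$ to a few nilpotent
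orbits, where we test it against the commuting scheme
(section~\ref{sec:nilp}). In section~\ref{sec:distr} we return to
arbitrary real forms, and extend Harish-Chandra's theorem to
pseudo-Riemannian symmetric spaces (Corollary~\ref{real}).

The use of the Fourier transform and of homogeneity along nilpotent
orbits is taken from \cite{HC,Se,LS2}. Li, Xiao and Yu \cite{LXY}
recently combined such arguments with Gaussian test functions to prove
that complex symmetric pairs are regular in the sense of Aizenbud and
Gourevitch; see also \cite{Ge}. Regularity concerns the action of a
finite group on invariant distributions. Theorem~\ref{main} concerns
all relations among invariant operators, and it yields a density
statement for orbital integrals (Corollary~\ref{density}).

Algebraic varieties and $D$-modules are taken over $\C$, and
equivariant $D$-modules are strongly equivariant; our reference for
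them is \cite{HTT}. We write $[\lambda]$ for the simple $\Lsl_2$-module
of highest weight $\lambda$, and we name nilpotent $\hat G$-orbits by
their Bala--Carter labels.

\section{Preliminaries}\label{prelim}

Fix a non-degenerate symmetric bilinear form $\inn\cdot\cdot$ on $\Lhg$
which is invariant under $\hat G$ and $\hat\tau$. Let $c\subset V$ be a
Cartan subspace, $W(c)$ its Weyl group, $n=\dim V$ and $r=\dim c$. The
centralizer $\Lhg^x=\Lg^x+V^x$ of $x\in V$ satisfies
\begin{equation}\label{KR}
V^x=V\cap[\Lg,x]^\perp,\qquad \dim V^x-\dim\Lg^x=\dim V-\dim\Lg,
\end{equation}
so that $\dim V^x=n-\frac12\dim\hat Gx$. The semisimple elements are
dense in $V$, and there are finitely many nilpotent orbits \cite{KR}.

Let $\cK\subset D$ be the annihilator of $\C[V]^G$, and set
\[ \cL=\cK/D\tau(\Lg),\qquad I=\cL^G. \]
Then $\cL$ is a coherent equivariant $D$-module and $I=\ker\rad$. In
orthonormal coordinates $z_i$ on $V$, put
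\[ q=\tfrac12\sum z_i^2,\qquad \Delta=\sum\partial_i^2,\qquad
\bh=\sum z_i\partial_i+\tfrac n2. \]
These operators are invariant, and $(q,\bh,-\frac12\Delta)$ is an
$\Lsl_2$-triple.

Choose a Cartan pair $(\theta,\tilde\theta)$ as in \cite[\S2]{GG}. Thus
$U=G^\theta$ is a maximal compact subgroup of $G$, and
$W=V^{\tilde\theta}$ is a $U$-stable real form of $V$ on which
$\inn\cdot\cdot$ is definite. Replacing $\tilde\theta$ by
$-\tilde\theta$ if necessary, we take the form to be positive on $W$,
and we take the $z_i$ to be real on $W$.

\begin{prop}\label{fourier}
There is an automorphism $\Phi$ of $\cA$ such that $\Phi(I)=I$,
$\Phi(q)=-\frac12\Delta$ and $\Phi(\bh)=-\bh$.
\end{prop}

\Pf We have $\C[V]^G=\C[W]^U$, and averaging over $U$ shows that this
space is dense in $C^\infty(W)^U$. Using radial cut-off functions, we
deduce that $\cK$ is the annihilator of the $U$-invariant Schwartz
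functions on $W$. These are permuted by the Fourier transform. Hence
$\cK$ is stable under the automorphism $z_j\mapsto i\partial_j$,
$\partial_j\mapsto iz_j$ of $D$. This automorphism commutes with $G$
and fixes $\tau(\Lg)$, so it induces the required $\Phi$. \EPf

\medskip

For a direct sum of pairs, $\cA$ and $\C[V]^G$ are the tensor products
of the corresponding objects of the summands. So $I=0$ if and only if
this holds for every summand. It holds trivially if $G$ acts trivially
on $V$. The next lemma is a standard application of slices (compare
\cite{Sc,LS2}).

\begin{lem}\label{descent}
Suppose that the radial parts map of $\Lhg^v$ is injective for every
nonzero $v\in c$. Then $DI\subset\cL$ is supported on the nilpotent
cone, and left multiplication by $q$ and by $\Delta$ is locally
nilpotent on $I$.
\end{lem}

\Pf Define $\cA(H,Y)$ and $I(H,Y)$ in the same way for any reductive
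group $H$ acting on a smooth affine variety $Y$. By \cite{Lu}, $v$ has
a saturated affine neighborhood $Y$ in $V^v$ such that
$Y\cat G_v\to V\cat G$ is \'etale and $X=G\times_{G_v}Y$ is the fiber
product of $V$ and $Y\cat G_v$ over $V\cat G$. Differential operators
commute with \'etale base change, so by flatness
\[ I(G,X)=\C[Y]^{G_v}\otimes_{\C[V]^G}I. \]
Both $\cA(G,X)$ and $\cA(G_v,Y)$ equal $\cA(G\times G_v,G\times Y)$,
whence $I(G,X)=I(G_v,Y)$. The latter is a localization of
$I(G_v,V^v)\subset I(G_v^\circ,V^v)=0$. Thus the $\C[V]^G$-module $I$
is supported at the origin. This proves the assertions about $DI$ and
$q$, and Proposition~\ref{fourier} gives the one about $\Delta$. \EPf

\medskip

Identify $T^*V$ with $V\times V$. The symbols of $\tau(\Lg)$ are the
coordinates of the map $(x,y)\mapsto[x,y]$; let $J$ be the ideal they
generate. Let $C$ be the closure of $G(c\times c)$, which is
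irreducible of dimension $n+r$, and let $J_C\supset J$ be its ideal.

\begin{lem}\label{symbols}
\begin{enumerate}
\item[(a)] If $J_C^G=J^G$, then $I=0$.
\item[(b)] If $(x,y)\in C$ and $\dim[\Lg^x,y]\geq\dim V^x-r$, then
$(x,y)$ is not in the characteristic variety of $\cL$.
\end{enumerate}
\end{lem}

\Pf Let $P\in\cK$ have order $k$. Applying $P$ to $(p-p(x))^k$, with
$p$ invariant, we see that its symbol vanishes at $(x,dp_x)$. For
regular semisimple $x$, the vectors $dp_x$ fill the Cartan subspace
through $x$. Therefore
\[ J\subset\mathrm{gr}\,D\tau(\Lg)\subset\mathrm{gr}\,\cK\subset J_C. \]
Taking invariants proves (a). The rank of the commutator map at $(x,y)$
is $\dim G(x,y)=n-\dim V^x+\dim[\Lg^x,y]$, which in (b) is at least
$n-r$. Near $(x,y)$, some $n-r$ elements of $J$ then cut out a smooth
variety of dimension $n+r$ containing $C$. Hence $J=J_C$ near $(x,y)$,
and $\mathrm{gr}\,\cL$ vanishes there. \EPf

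\section{Nilpotent orbits}\label{sec:nilp}

Let $e\in V$ be nilpotent. Complete it to an $\Lsl_2$-triple $(e,h,f)$
with $h\in\Lg$ and $f\in V$, taking $h=f=0$ if $e=0$. The
\emph{weights} of a subspace are the eigenvalues of $\mathrm{ad}\,h$ on
it, and are indicated by subscripts. The centralizer of the triple is
$\Lr=\Lhg^e_0$. Let $d=\dim V^e$, let $\lambda_1,\ldots,\lambda_d\geq0$
be the weights of $V^e$, and put
\[ w_i=1+\tfrac12\lambda_i,\qquad w(e)=w_1+\cdots+w_d. \]
The element $e$ is called \emph{distinguished} if $V^e_0=0$.

The form $\inn a{(\mathrm{ad}f)^\lambda b}$ is non-degenerate on
$\Lhg^e_\lambda$. For $\lambda=0$, it follows that $e$ is distinguished
if $V^e$ is isotropic. For odd $\lambda$, both $\Lg^e_\lambda$ and
$V^e_\lambda$ are isotropic for that form, so
\begin{equation}\label{odd}
\dim V^e_\lambda=\tfrac12\dim\Lhg^e_\lambda\qquad\mbox{($\lambda$ odd).}
\end{equation}

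\begin{lem}\label{slice}
Let $\Omega$ be a $G$-stable open subset of $V$ in which $Ge$ is
closed, and let $\cN$ be a coherent equivariant $D$-module on $\Omega$
supported on $Ge$. Consider the $\cA$-module
$N=\Gamma(\Omega,\cN)^G$.
\begin{enumerate}
\item[(a)] The operator $\bh$ is diagonalizable on $N$, with
finite-dimensional eigenspaces and eigenvalues in
$\frac n2-w(e)-\frac12\mathbf Z_{\geq0}$. On sections killed by the
ideal of $Ge$ it acts by $\frac n2-w(e)$.
\item[(b)] If the eigenvalue $\frac n2-w(e)$ occurs, then every element
of $\Lr\cap\Lg$ has trace zero on $V^e$.
\item[(c)] If $e$ is not distinguished, then $\Delta$ is injective on
$N$.
\end{enumerate}
\end{lem}

\Pf The affine space $S=e+V^f$ meets $Ge$ only at $e$, and
transversally. The pull-back of $\cN$ by the smooth map $G\times S\to V$
is $\mathcal O_G\boxtimes\cN|_S$, so $N$ embeds in $\cN|_S$. By
Kashiwara's theorem, $\cN|_S$ is a finite sum of copies of the delta
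module $\C[\partial_1,\ldots,\partial_d]\delta$ at $e$.

The vector field $z\mapsto z-\frac12[h,z]$ acts on $N$ as
$\bh-\frac n2$. It is tangent to $S$, where it equals
$\sum w_i\zeta_i\partial_i$ in suitable linear coordinates $\zeta_i$.
It multiplies $\partial^\alpha\delta$ by $-\sum(\alpha_i+1)w_i$, which
gives (a). An element of $\Lr\cap\Lg$ defines a linear vector field on
$S$. This field kills $N$, and multiplies $\delta$ by its trace on
$V^e$, up to sign. This gives (b).

Filter $\cN$ by the kernels of the powers of the ideal of $Ge$. The
associated graded sheaf is locally free over the symmetric algebra of
the normal bundle. On it, $\Delta$ induces multiplication by the
restriction of $\inn\cdot\cdot$ to the conormal spaces. By (\ref{KR})
the conormal space at $e$ is $V^e$, and (c) follows. \EPf

\begin{prop}\label{criterion}
Under the hypothesis of Lemma~\ref{descent}, $I$ is finite-dimensional.
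If $I\neq0$, then there is a distinguished $e\in V$ with the following
properties.
\begin{enumerate}
\item[(i)] $w(e)\leq\frac n2$, and if equality holds then $\Lr$ acts on
$V^e$ with trace zero.
\item[(ii)] If $e$ is even, then $\dim[\Lg^e,y]<d-r$ for every
$y\in V^e$.
\end{enumerate}
\end{prop}

\Pf Suppose $I\neq0$, and let $\cN=DI$. Choose an orbit $Ge$ of maximal
dimension in the support of $\cN$, and let $\Omega$ be the complement
of the other orbits in the support. The image $\bar I$ of $I$ in
$\Gamma(\Omega,\cN)^G$ is nonzero. By Lemmas~\ref{descent}
and~\ref{slice}(a), it is a sum of finite-dimensional $\Lsl_2$-modules
whose weights are bounded above and have finite multiplicities. So
$\bar I$ is finite-dimensional. The kernel of $I\to\bar I$ generates a
$D$-module with smaller support, and repeating the argument gives
$\dim I<\infty$.

Since $\Delta$ is nilpotent on $\bar I$, the element $e$ is
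distinguished. Since $\bh$ has a non-negative eigenvalue on $\bar I$,
Lemma~\ref{slice} gives (i).

The characteristic variety of $\cN\subset\cL$ contains the conormal
bundle of $Ge$, and in particular $\{e\}\times V^e$. By
Lemma~\ref{symbols}(b), it remains to see that this set lies in $C$ when
$e$ is even (compare \cite{PY}). For $t\neq0$, the element $x_t=e+t^2f$
is $\hat G$-conjugate to $th$. It is therefore semisimple, and
$\dim\Lhg^{x_t}=\dim\Lhg^e$ by evenness. By (\ref{KR}), the spaces
$V^{x_t}$ have constant dimension and converge to $V^e$ as $t\to0$.
Semisimple elements are dense in $V^{x_t}$, and each of them lies in a
Cartan subspace together with $x_t$. Hence
$\{x_t\}\times V^{x_t}\subset C$, and we pass to the limit. \EPf

\medskip

To compute $V^e$, let $R\subset\hat G$ be the connected group with Lie
algebra $\Lr$, and let $L$ be the centralizer in $\hat G$ of a maximal
torus of $R$. Its Lie algebra $\Ll$ is the Levi subalgebra in the
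Bala--Carter label of $e$. Denote by $A_L$ the centralizer of the triple
in the adjoint group of $L$. This finite group is trivial if $e$ is
regular in $\Ll$ or of type $D_5(a_1)$ or $E_6(a_1)$, and has order two
for $E_6(a_3)$ \cite[\S13.1]{Ca}.

\begin{lem}\label{signs}
Suppose that $\hat\tau$ is inner and $e$ is distinguished. Then there is
an element $s\in L$, centralizing $R$ and the triple, such that
$\hat\tau=i^\lambda s$ on $\Lhg_\lambda$ for all $\lambda$. If $A_L$ is
trivial, then $s$ lies in the centers of both $L$ and $R$.
\end{lem}

\Pf Put $s=\hat\tau\exp(-\frac{\pi i}2\mathrm{ad}\,h)$. It fixes the
triple and $\Lr$, so it lies in $L$. If $A_L$ is trivial, $s$ is central
in $L$. Since $\hat G$ is adjoint, the center of $L$ is connected, and
it is the chosen maximal torus of $R$. \EPf

\section{The classification}\label{sec:classif}

Two more lemmas precede the proof of Theorem~\ref{main}. The first one
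follows the treatment of commuting matrices by Vaccarino \cite{Va} and
Domokos \cite{Do}, with Pfaffians as in Chen and Ng\^o \cite{CN}.
Nadimpalli and Pattanayak have obtained results of this kind for several
classical pairs. We include a proof that covers the cases we need.

\begin{lem}\label{classical}
We have $J_C^G=J^G$ for the pairs of types AII, AIII, CII and DIII, and
for $(\Lso_{a+b},\Lso_a+\Lso_b)$ with $a\neq b$.
\end{lem}

\Pf Let $E$ be the natural module of $\Lhg$. Except in type AII, we have
$E=E_+\oplus E_-$ with $\dim E_+\leq\dim E_-$, and $V$ interchanges the
summands. In type AII we take $\Lhg=\mathfrak{gl}(E)$ and $E_+=E$, and
the word ``even'' is to be omitted below. We compute modulo $J$, so the
generic elements $x,y\in V$ commute.

By the first fundamental theorem for the classical groups,
$\C[V\times V]^G$ is spanned by complete contractions of copies of $x$
and $y$ and, for $\Lso_a+\Lso_b$, of at most one volume form on each of
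$E_\pm$. Suppose a volume form occurs. Since $a\neq b$, two indices of
one volume form are joined by an even word in $x$ and $y$. Such a word
is symmetric modulo $J$, so the contraction lies in $J$. Hence in all
cases $B=\C[V\times V]^G/J^G$ is generated by the traces
\[ T(u)=\tr\,u(x,y)|_{E_+}, \]
where $u$ is an even polynomial in two commuting variables without
constant term. In the usual coordinates on $c\times c$, we have
$T(u)=\nu\sum_{i=1}^ru(x_i,y_i)$, with $\nu=2$ in types AII, CII and
DIII, and $\nu=1$ otherwise.

Let $F\subset B$ be the span of the products $T(u_1)\cdots T(u_k)$ with
$k\leq r$ and with the $u_j$ monomials. These products are linearly
independent on $c\times c$, as one sees from the terms that involve $k$
distinct indices $i$. So it suffices to prove $F=B$. By polarization and
induction on the number of factors, it is enough to show that
$T(u)^{r+1}\in F$ for all $u$. This holds whenever the series
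\[ \det(1+tu|_{E_+})^{1/\nu}
=\exp\Big(\sum_{k\geq1}\frac{(-1)^{k-1}}{\nu k}\,T(u^k)\,t^k\Big) \]
is a polynomial of degree at most $r$, by the vanishing of the
coefficient of $t^{r+1}$.

If $\nu=1$, this is clear because $\dim E_+=r$. If $\nu=2$, then
$\dim E_+\leq2r+1$. For skew-symmetric maps $\beta:E_+\to E_+^*$ and
$\alpha:E_+^*\to E_+$, the polynomial $\det(1+t\alpha\beta)$ is the
square of a Pfaffian of degree at most $r$ in $t$. In types AII and
CII, $u|_{E_+}$ is self-adjoint for a symplectic form, so it is such a
product $\alpha\beta$.

In type DIII we have $E_-=E_+^*$, and odd polynomials in $x,y$ give
skew-symmetric maps. Thus $T(u)^{r+1}\in F$ if $u$ is a product of two
odd polynomials. Now let the quadratic part of $u$ be a product of two
independent linear forms. Solving degree by degree, we can write $u$ as
a product of two odd polynomials up to terms of arbitrarily high degree.
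Since $F$ is graded, $T(u)^{r+1}\in F$. By density this holds for all
$u$. \EPf

\medskip

Let $H$ be the rational Cherednik algebra generated by $W(c)$, $\C[c]$
and the Dunkl operators
\[ \partial_v+\sum_\alpha k_\alpha\frac{\alpha(v)}\alpha(1-s_\alpha),
\qquad k_\alpha=\tfrac12(m_\alpha+m_{2\alpha}), \]
where $v\in c$ and $\alpha$ runs over the indivisible positive roots.
Let $\be$ be the averaging idempotent of $W(c)$. The surjectivity
theorem of \cite{BLNS} says that the image of $\rad$ is
$A_\kappa=\be H\be$, acting on $\C[c]^{W(c)}$. It sends $\bh$ to the
spherical part of the Euler element of $H$.

\begin{lem}\label{cherednik}
In type EIX, there is no finitely generated $A_\kappa$-module on which
$\bh$ is diagonalizable with real eigenvalues and least eigenvalue $0$.
\end{lem}

\Pf Let $M$ be such a module. The right $A_\kappa$-module $H\be$ is
generated by finitely many homogeneous elements. So
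$H\be\otimes_{A_\kappa}M$ is a finitely generated $H$-module with weights
bounded below. It belongs to the category $\mathcal O$, and its
$W(c)$-invariant part is $M$. The Grothendieck group of $\mathcal O$ is
spanned by the standard modules \cite{GGOR}. Therefore
\begin{equation}\label{character}
(1-t^2)(1-t^6)(1-t^8)(1-t^{12})\,\tr_M(t^{\bh})
\end{equation}
is a linear combination of the Laurent polynomials
$t^{c_\phi}f_\phi(t)$. Here $\phi$ runs over the $25$ irreducible
characters of $W(c)=W(F_4)$, $f_\phi$ is the fake degree, and
$c_\phi=\frac r2+\sum k_\alpha\phi(s_\alpha)/\phi(1)$.

There are $12$ positive roots of multiplicity $1$ and $12$ of
multiplicity $8$. If $\epsilon_1$ and $\epsilon_8$ are the corresponding
values of $\phi(s_\alpha)/\phi(1)$, then
$c_\phi=2+6\epsilon_1+48\epsilon_8$. As in \cite{Ca}, write $\phi_{a,b}$
for a character of degree $a$ whose fake degree has order $b$ at $t=0$.
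Put $g=(1+t^4)(1+t^6)$ and $g'=(1+t^2+t^4)(1+t^4+t^8)$. The character
table and Molien's formula give the following data for the eight
characters with $\epsilon_8<0$.
\[ \begin{array}{c|c|c|c|c}
\phi&(\epsilon_1,\epsilon_8)&c_\phi&f_\phi&t^{c_\phi}f_\phi\\ \hline
\phi_{2,16}&(0,-1)&-46&t^{16}(1+t^4)&t^{-30}(1+t^4)\\
\phi_{1,24}&(-1,-1)&-52&t^{24}&t^{-28}\\
\phi_{1,12}&(1,-1)&-40&t^{12}&t^{-28}\\
\phi_{8,9}&(0,-1/2)&-22&t^9(1+t^2)g&t^{-13}(1+t^2)g\\
\phi_{4,13}&(-1/2,-1/2)&-25&t^{13}g&t^{-12}g\\
\phi_{4,7}&(1/2,-1/2)&-19&t^7g&t^{-12}g\\
\phi_{9,10}&(-1/3,-1/3)&-16&t^{10}g'&t^{-6}g'\\
\phi_{9,6}&(1/3,-1/3)&-12&t^6g'&t^{-6}g'
\end{array} \]
The other characters have $c_\phi>0$, except for a second $\phi_{2,16}$
with $c_\phi=-4$ and a second $\phi_{8,9}$ with $c_\phi=-1$. For all of
them, $t^{c_\phi}f_\phi$ has positive order. The last column contains
five different polynomials, and their orders are distinct and negative.
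Hence no linear combination has order $0$. But (\ref{character}) has
order $0$, a contradiction. \EPf

\medskip

\textit{Proof of Theorem~\ref{main}.}
We may assume that the pair is irreducible, and we argue by induction on
$\dim\Lhg$. The adjoint actions, the split pairs and EII are nice, so
they are covered by \cite{LS2}. The remaining classical pairs are
covered by Lemmas~\ref{classical} and~\ref{symbols}(a). This leaves
\[ \begin{array}{c|cccccc}
&\mathrm{EIV}&\mathrm{EIII}&\mathrm{EVII}&\mathrm{EVI}&\mathrm{FII}&
\mathrm{EIX}\\ \hline
(n,r)&(26,2)&(32,2)&(54,3)&(64,4)&(16,1)&(112,4)
\end{array} \]
A proper Levi subalgebra of $\Lhg$ has no ideal of type $F_4$ or $E_8$.
So the hypothesis of Lemma~\ref{descent} holds by induction, and $I$ is
finite-dimensional in all six cases.

For the first four pairs, suppose $I\neq0$ and let $e$ be as in
Proposition~\ref{criterion}. Since every $w_i$ is at least $\frac32$,
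condition (i) gives $d\leq\frac n3$. The orbits $\hat Ge$ that meet $V$
are listed in \cite{Dj}; their weighted diagrams are those compatible
with the Satake diagram. The ones with $d\leq\frac n3$ are the
following, with $d$ in brackets:
\begin{align*}
\mathrm{EIV}:\ &2A_2\,(2);\\
\mathrm{EIII}:\ &A_2+A_1\,(9),\ 2A_2\,(8),\ A_3\,(6),\ A_4\,(2);\\
\mathrm{EVII}:\ &A_2+A_1\,(16),\ A_3\,(12),\ 2A_2\,(12),\
(A_3+A_1)''\,(11),\ A_4\,(4),\ A_5''\,(3);\\
\mathrm{EVI}:\ &2A_2+A_1\,(19),\ (A_3+A_1)'\,(18),\ D_4(a_1)\,(17),\
D_4\,(16),\\
&A_3+A_2\,(15),\ A_4\,(14),\ A_4+A_1\,(12),\ D_5(a_1)\,(11),\
A_4+A_2\,(11),\\
&A_5'\,(10),\ E_6(a_3)\,(9),\ D_5\,(8),\ A_6\,(7),\ E_6(a_1)\,(5),\
E_6\,(4).
\end{align*}
The last orbit of each list is even and has $d=r$, which contradicts
(ii).

Let $\mu_\lambda$ be the multiplicity of $[\lambda]$ in $\Lhg$
(see \cite{La}). The odd weights of $V^e$ are determined by (\ref{odd}).
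Filling the remaining places with the smallest available positive even
weights gives a lower bound for $w(e)$. In the following cases it
contradicts (i).
\[ \begin{array}{c|c|l|c|c}
&e&\mu_1,\mu_2,\ldots&w(e)\geq&n/2\\ \hline
\mathrm{EIII}&A_2+A_1&8,8,6,1&35/2&16\\ \hline
\mathrm{EVII}&A_2+A_1&16,16,8,1&30&27\\
&A_3&0,1,16,7,0,1&31&\\ \hline
\mathrm{EVI}&2A_2+A_1&10,11,8,6,2&39&32\\
&(A_3+A_1)'&6,6,10,7,2,1&83/2&\\
&D_4(a_1)&0,15,0,13,0,2&36&\\
&D_4&0,1,0,0,0,14,0,0,0,1&64&\\
&A_3+A_2&4,8,8,4,4,3&34&\\
&A_4&0,7,0,9,0,7,0,1&35&\\
&A_5'&0,1,2,3,6,1,0,3,2,1&67/2&
\end{array} \]

For the other orbits $\hat\tau$ is inner, and we use the element $s$ of
Lemma~\ref{signs}. On a summand of $\Lhg$ where $s=1$, the space $V^e$
consists of the highest vectors of weight $2$ modulo $4$. Where $s=-1$,
it consists of those of weight $0$ modulo $4$. In a summand
$[\lambda]\otimes\C^k$, the group $R$ acts on the second factor.

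Two cases will involve the decomposition
\begin{equation}\label{e7}
\Le_7=\Lso_{12}+\Lsl_2+\Sigma\otimes\C^2,
\end{equation}
where $\Sigma$ is a half-spin module, with $e=e_1+e_2$,
$e_1\in\Lso_{12}$ and $0\neq e_2\in\Lsl_2$. Let $\xi_\pm$ be a weight
basis of $\C^2$ with $e_2\xi_-=\xi_+$. A highest vector $v\in\Sigma$ of
weight $a>0$ for the triple $(e_1,h_1,f_1)$ gives two elements of
$\Lhg^e$,
\[ v^+=v\otimes\xi_+,\qquad
v^-=v\otimes\xi_--\tfrac1a f_1v\otimes\xi_+, \]
of weights $a+1$ and $a-1$. Up to a nonzero constant, they satisfy
\begin{equation}\label{brackets}
[e_2,v^-]=v^+,\qquad [v^+,v^-]=v*v.
\end{equation}
Here $*:S^2\Sigma\to\Lso_{12}$ is the map that defines the bracket in
(\ref{e7}). The product of two weight vectors of $\Lso_{12}$ under $*$
is nonzero if the sum of their weights is a root.

\smallskip

\textit{(a) Type EIII.}

\ \textit{(a.1)} For $2A_2$ we have $R=G_2$ and
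$\Le_6=\Lr+([4]+[2])\otimes(\C+\C^7)$. Thus $s=1$ and $V^e=\C+\C^7$. A
generic $R$-orbit in $V^e$ has dimension $6=d-r$, contrary to (ii).

\ \textit{(a.2)} For $A_3$, write $\Le_6=\Lso_{10}+\C Z+\C^{16}+\C^{16*}$,
with $e\in\Lso_{10}$ of Jordan type $(5,1^5)$. Then $\Lr=\Lso_5+\C Z$,
and each half-spin module is $[3]\otimes\C^4$. The weights of $V^e$ are
$6$ and $2$, from $\Ll$, and four times $3$. So $w(e)=16=\frac n2$. The
$\Lr$-module $V^e_3$ lies in one of the two half-spin modules. Hence $Z$
has nonzero trace on $V^e$, contrary to (i).

\smallskip

\textit{(b) Type EVII.}

\ \textit{(b.1)} For $2A_2$, the group $R=G_2\times SO_3$ has trivial
center, so $s=1$. Then $d\geq\mu_2=22$, whereas $d=12$.

\ \textit{(b.2)} For $(A_3+A_1)''$, use (\ref{e7}) with $e_1$ of type
$(5,1^7)$. Then $R=Spin_7$, $\Sigma=[3]\otimes\C^8$ and
$\Lso_{12}=\Lr+[6]+[2]+[4]\otimes\C^7$. The element $s$ is trivial on
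$\Lso_{12}+\Lsl_2$, which contributes the weights $6,2,2$. If $s=-1$ on
$\Sigma\otimes\C^2$, then $w(e)=8+24>27$. So $s=1$.

Let $v$ be the highest vector of $[3]\otimes\psi$, where $\psi\in\C^8$
is not isotropic, and take $y=v^-\in V^e$. Then $[\Lr,y]$ has dimension
$7$ and weight $2$. The highest root of $\Lso_{12}$ is the sum of two
weights of $\Sigma$ on which $h_1$ takes the value $3$. So
$\psi\mapsto v*v$ is a nonzero invariant quadratic form with values in
the highest root space. By (\ref{brackets}), $[v^+,y]$ is nonzero of
weight $6$. Thus $\dim[\Lg^e,y]\geq8=d-r$, contrary to (ii).

\ \textit{(b.3)} For $A_4$, we have $\dim(V^e\cap\Ll)=2<d$. So the
center of $L$ acts non-trivially on $V^e$. Since $d-r=1$, this
contradicts (ii).

\smallskip

\textit{(c) Type EVI.} We contradict (i) in the first two cases. The
other five orbits are even, and we contradict (ii).

\ \textit{(c.1)} For $D_5(a_1)$, we have $\mu_1=\mu_5=\mu_7=4$, so the
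odd weights contribute $19$ to $w(e)$. The weights of $V^e\cap\Ll$ are
$10,6,6,2,2$, and they contribute $18$. Hence $w(e)=37>32$.

\ \textit{(c.2)} For $A_4+A_1$, we have $\mu_1=\mu_3=\mu_5=4$ and
$\mu_7=2$. So there are seven odd weights, and they contribute
$\frac{39}2$. The weights $6,2,2$ of $V^e\cap\Ll$ contribute $8$. Two
even weights remain. Apart from $\Ll$, the eigenspaces of the center of
$L$ that carry even weights are isomorphic to $[4]$ or to $[6]+[2]$, and
$s$ is a scalar on each. So the two weights are $4,4$ or $6,2$. In both
cases $w(e)=\frac{67}2>32$.

\ \textit{(c.3)} For $A_6$, we have $R=SO_3$, $s=1$ and
\[ \Le_7=[10]+[2]+[6]\otimes\C^5+([12]+[8]+[4]+[0])\otimes\C^3, \]
with $\C^3$ and $\C^5$ irreducible. A generic $R$-orbit in
$V^e_6=\C^5$ has dimension $3=d-r$.

\ \textit{(c.4)} For $A_4+A_2$, again $R=SO_3$ and $s=1$. Take $e$ of
Jordan type $(5,3)$ in $\Lsl_8\subset\Le_7=\Lsl_8+\Lambda^4\C^8$. With
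$\C^k$ irreducible under $R$, this gives
\[ \Le_7=\Lr+[2]\otimes(\C+\C^5)+[4]\otimes(\C^3+\C^7)+[6]\otimes\C^5
+[8]\otimes\C^3. \]
Identify the Jordan blocks with $\C[t]/(t^5)$ and $\C[t]/(t^3)$. Let
$b\in\Lsl_8$ be the projection of the first onto the second, and let $a$
be multiplication by $t^3$ from the second to the first. Their weights
under the center of $L$ are twice the roots of $R$, so
$a\in\C^7\subset\Lg^e_4$ and $b\in\C^5\subset V^e_2$. Moreover
$[a,b]=e^3\neq0$.

So the bracket $\C^7\otimes\C^5\to V^e_6=\C^5$ is a nonzero multiple of
the action of the second summand of $\Lso_5=\Lr+\C^7$. Let
$0\neq y\in\C^5$. A vector $z$ is orthogonal to $\C^7\cdot y$ exactly
when $y\wedge z\in\Lr$. Nonzero elements of $\Lr$ have rank $4$ on
$\C^5$, so this forces $z\in\C y$. Hence $\dim\C^7\cdot y=4$. For generic
$y$ we also have $\dim[\Lr,y]=3$, and $4+3=d-r$.

\ \textit{(c.5)} For $D_5$, take $e$ regular in $\Lso_9$, where
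\[ \Le_7=\Lso_9+\Lso_4+\C^9\otimes\C^3+\C^{16}\otimes\C^4 \]
and $R=SO_4$. Here $\Lso_9=[14]+[10]+[6]+[2]$, $\C^9=[8]$ and
$\C^{16}=[10]+[4]$. If $s=1$, then $w(e)=44$. So $s=-1$ on
$\C^{16}\otimes\C^4$.

Let $v_{10},v_4\in\C^{16}$ be the highest vectors, and take
$y=v_4\otimes\psi$ with $\psi$ not isotropic. Then $\dim[\Lr,y]=3$. We
compute in the subalgebra $\mathfrak f_4=\Lso_9+\C^{16}\otimes\psi$. The
vector $v_{10}$ has spin weight $\frac12(1,1,1,1)$. The vector $v_4$ is a
combination of vectors of spin weights $\frac12(1,1,-1,-1)$ and
$\frac12(1,-1,1,1)$, and both occur because neither is killed by $e$.
Only the first of these weights adds up to a root with
$\frac12(1,1,1,1)$. Hence $[v_{10}\otimes\psi,y]$ is nonzero of weight
$14$, and $\dim[\Lg^e,y]\geq4=d-r$.

\ \textit{(c.6)} For $E_6(a_3)$, use (\ref{e7}) with $e_1$ regular in the
summand $\Lsl_6$ of
$[\Ll,\Ll]=\Le_6=\Lsl_6+\Lsl_2+\Lambda^3\C^6\otimes\C^2$. Then $R=SO_3$,
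and under the triple of $e_1$,
\begin{align*}
\Lso_{12}&=[10]+[6]+[2]+([8]+[4]+[0])\otimes\C^3,\\
\Sigma&=[9]+[3]+[5]\otimes\C^3.
\end{align*}
The group $A_L$ is generated by the involution that defines (\ref{e7}),
and this involution centralizes $R$. So $s$ is trivial on
$\Lso_{12}+\Lsl_2$ and is $\pm1$ on $\Sigma\otimes\C^2$. The plus sign
gives $w(e)=34$, so the minus sign holds.

Let $v_3,v_5\in\Lambda^3\C^6$ be highest vectors of weights $3$ and $5$.
Then $y=e_2+v_5^-$ lies in $V^e$, while $v_3^-$, $v_5^+$ and the matrix
$e_1^2\in\Lsl_6$ lie in $\Lg^e$. In a basis of $\C^6$ with
$e_1\eta_i=\eta_{i-1}$, we have $v_5=\eta_{125}-\eta_{134}$, where
$\eta_{ijk}=\eta_i\wedge\eta_j\wedge\eta_k$. Hence
\[ e_1^2\cdot v_5=2\eta_{123}\neq0,\qquad
v_5*v_5=-2\,\eta_{125}*\eta_{134}\neq0. \]
So $[e_1^2,y]$ and $[v_5^+,y]$ are nonzero, of weights $8$ and $10$. The
space $[\Lr,y]$ has dimension $2$ and weight $4$, and comes from
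$[5]\otimes\C^3$. The component of weight $4$ of $[v_3^-,y]$ is $-v_3^+$,
which is not in that space. Thus $\dim[\Lg^e,y]\geq5=d-r$.

\ \textit{(c.7)} For $E_6(a_1)$, the element $s$ is trivial on
$\Le_6=\Lsp_8+\Lambda^4_0\C^8$, and $e$ is regular in $\Lsp_8$. We have
$\Lsp_8=[14]+[10]+[6]+[2]$, so $\Lsp_8^e\subset V^e$. Also
$\Lambda^4_0\C^8=[16]+[10]+[8]+[4]$. By Kostant's theorem \cite{Ko}, the
subspace of $\Lambda^4_0\C^8$ killed by $\Lsp_8^e$ has the dimension of
the zero weight space, namely $2$. For weight reasons it contains the
highest vectors of $[16]$ and $[8]$. So the highest vector of $[4]$,
which lies in $\Lg^e$, does not commute with $V^e$. Since $d-r=1$, this
is enough.

\smallskip

We have shown that $I=0$ for EIII, EIV, EVI and EVII.

\smallskip

\textit{(d) Types FII and EIX.} Consider the decompositions
\begin{align*}
\mathfrak f_4&=\Lso_3+\Lsl_4+\C^3\otimes\Lambda^2\C^4
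+\C^2\otimes\C^4+\C^2\otimes\C^{4*},\\
\Le_8&=\Lso_{10}+\Lsl_4+\C^{10}\otimes\Lambda^2\C^4
+\C^{16}\otimes\C^4+\C^{16*}\otimes\C^{4*}.
\end{align*}
Take $e$ regular in $\Lso_3$, respectively of Jordan type $(7,3)$ in
$\Lso_{10}$. In the second case,
\begin{gather*}
\Lso_{10}=[10]+[8]+2[6]+[4]+2[2],\\
\C^{10}=[6]+[2],\qquad \C^{16}=[7]+[5]+[1].
\end{gather*}
In both cases $\Lr=\Lsl_4$. Let $s$ be the scalar $i$ in $SL_4$, and
define $\hat\tau=s\exp(\frac{\pi i}2\mathrm{ad}\,h)$. Both $s^2$ and
$\exp(\pi i\,\mathrm{ad}\,h)$ act by $-1$ on the last two summands and
trivially on the others. So $\hat\tau$ is an involution, and $e,f\in V$.
With exponents denoting multiplicities, we find
\[ \begin{array}{c|l|c|c|c}
\Lhg&\mbox{weights of $V^e$}&d&\dim\Lhg^e&w(e)\\ \hline
\mathfrak f_4&2,\,1^4&5&30&8\\
\Le_8&10,\,7^4,\,6^2,\,5^4,\,2^2,\,1^4&17&58&56
\end{array} \]
By (\ref{KR}), $\dim V-\dim\Lg$ is $-20$, respectively $-24$. So the
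pairs are FII and EIX, and in both cases $w(e)=\frac n2$.

The identity component of $G_e$ has no non-trivial characters. Hence the
determinant of the conormal bundle of $Ge$ is an equivariant flat line
bundle on $Ge$. Let $\cN$ be its $D$-module direct image in the
complement $\Omega$ of the boundary of $Ge$. The subsheaf of $\cN$ killed
by the ideal of $Ge$ is this line bundle tensored with the determinant of
the normal bundle, so it has a nonzero invariant section $u$. By
Lemma~\ref{slice}(a), $\bh u=0$, and $0$ is the largest eigenvalue of
$\bh$ on $\cA u$. In particular $qu=0$, and so $q\Delta u=0$.

In type FII, the operator $(\bh-8)(\bh+6)-2q\Delta$ is a multiple of the
Casimir operator of $SO_{16}$. It kills $\C[V]^G=\C[q]$, so its class
lies in $I$. It sends $u$ to $-48u$, so $I\neq0$.

In type EIX, suppose that $I=0$. Then $\cA=A_\kappa$, and the twist of
$\cA u$ by the automorphism $\Phi$ of Proposition~\ref{fourier}
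contradicts Lemma~\ref{cherednik}. Hence $I\neq0$ in this case too. \EPf

\section{Invariant distributions}\label{sec:distr}

In this section the pair has no factor of type FII or EIX. Consider a
real form $\Lhg_{\R}=\Lg_{\R}+V_{\R}$ of it, so that $V_{\R}$ is the
tangent space of a pseudo-Riemannian symmetric space. A distribution on
an open subset of $V_{\R}$ is called \emph{locally invariant} if it is
killed by $\tau(\Lg)$.

\begin{cor}\label{real}
If $P\in D^G$ kills the $U$-invariant polynomials on the compact form
$W$, then it kills every locally invariant distribution on every real
form. Thus $A_\kappa$ acts on the locally invariant distributions.
\end{cor}

\Pf By Theorem~\ref{main}, $P\in D\tau(\Lg)$. \EPf

\medskip

Finally, regard $V$ itself as a real vector space, with the Hermitian
norm $|z|^2=\inn z{\tilde\theta z}$ of the Cartan pair. The
\emph{Hermite functions} are the products of $e^{-|z|^2}$ with
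polynomials in $z$ and $\bar z$. They are dense in the Schwartz space.
For these test functions we obtain the density principle of \cite{RR};
we do not claim it for arbitrary Schwartz functions.

\begin{cor}\label{density}
A Hermite function whose integrals over the regular semisimple
$G$-orbits vanish is annihilated by every $G$-invariant tempered
distribution.
\end{cor}

\Pf Let $\varphi$ be the function and $T$ the distribution. Since
$\partial_ie^{-|z|^2}=-\bar z_ie^{-|z|^2}$, we can write
$\varphi=P^te^{-|z|^2}$, where $P\in D$ and $P^t$ is its transpose.
Averaging over $U$ changes neither the orbital integrals nor
$T(\varphi)$, so we may assume that $P\in D^G$. For $p\in\C[V]^G$, the
function $p\,\overline{Pp}$ is $G$-invariant. Integrating along the
orbits, and then by parts, gives
\[ 0=\int_V\varphi\;p\,\overline{Pp}=\int_V|Pp|^2e^{-|z|^2}. \]
Thus $P\in\cK$, and $P\in D\tau(\Lg)$ by Theorem~\ref{main}. Since $G$ is
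a complex group, the holomorphic vector fields $\tau(\Lg)$ kill $T$.
Therefore $T(\varphi)=(PT)(e^{-|z|^2})=0$. \EPf

\medskip

Let $\gamma$ be a unitary transformation of $V$ that normalizes $G$ and
preserves every closed orbit. Applying Corollary~\ref{density} to
$\varphi-\varphi\circ\gamma$ shows that $\gamma$ fixes all invariant
tempered distributions. This is the kind of invariance on which the
regularity theorem of \cite{LXY} rests.

\end{document}
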